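\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Full Belyi maps with prescribed bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Belyi map of degree $m$ is \emph{full} if its monodromy group is $A_m$ or $S_m$. Let $P$ be the set of primes dividing the order of a nonabelian finite simple group, for example $P=\{2,3,5\}$. We prove Roberts' conjecture that there are full Belyi maps over $\QQ$, of arbitrarily large degree, with good reduction outside $P$. We prove the same for covers of every hyperbolic curve. The covers are pulled back from a component of a Hurwitz space, and a smooth $\QQ$-rational point on the admissible covers completion shows that this component is defined over $\QQ$. It follows that the Galois group of the maximal extension of $\QQ$ unramified outside $P$ has arbitrarily large alternating composition factors.
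\end{abstract}
\maketitle

\section{Introduction}

A \emph{Belyi map} is a connected finite cover of $\PP^1$ unramified outside $\{0,1,\infty\}$. A cover of degree $m$ is called \emph{full} if its geometric monodromy group is $A_m$ or $S_m$. A Belyi map over $\QQ$ has \emph{good reduction outside} a finite set of primes $P$ if it extends to a finite \'etale cover of $\PP^1_{\ZZ[1/P]}\setminus\{0,1,\infty\}$. The general criterion for good reduction \cite{SGA1,Beckmann} applies to primes that do not divide the order of the monodromy group, so for a full map it says nothing about the primes up to $m$. It has been an open question whether any fixed $P$ allows full Belyi maps of unbounded degree.

Throughout, $T$ is a nonabelian finite simple group and $P$ is the set of primes dividing $|T|$. In particular $2\in P$. Roberts \cite{Roberts} conjectured that every such $P$ allows them. We prove this conjecture.

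\begin{theorem}\label{thm:belyi}
There are full Belyi maps of arbitrarily large degree that are defined over $\QQ$ and have good reduction outside $P$.
\end{theorem}

The thrice-punctured line plays no special role. A \emph{hyperbolic curve} over a ring $R$ is a curve $X=\overline X\setminus D$, where $\overline X$ is a smooth proper $R$-curve with geometrically connected fibers of genus $g_X$, the divisor $D$ is finite \'etale over $R$ (possibly empty), and $2g_X-2+\deg D>0$.

\begin{theorem}\label{thm:curves}
Let $R$ be a Dedekind domain of characteristic zero in which the primes of $P$ are invertible, and let $X$ be a hyperbolic curve over $R$. Then $X$ has finite \'etale covers of arbitrarily large degree that are full on every geometric fiber.
\end{theorem}

Let $\QQ_k=\QQ(\cos(2\pi/2^{k+2}))$ be the $k$th layer of the cyclotomic $\ZZ_2$-extension of $\QQ$. Specializing our covers gives the following two statements.

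\begin{cor}\label{cor:fields}
There are infinitely many $m$ with this property: for all large $k$, the field $\QQ_k$ has a Galois extension with group $A_m$ or $S_m$ that is unramified at all finite primes not above $P$. Hence, for infinitely many $m$, some Galois number field unramified outside $P$ has $A_m$ as a composition factor of its Galois group over $\QQ$.
\end{cor}

\begin{cor}\label{cor:charp}
Over an algebraically closed field of odd characteristic, every smooth projective connected curve of genus at least $2$ has full \'etale covers of arbitrarily large degree.
\end{cor}

Here is the plan. Let $\cH_g$ be the Hurwitz space of connected $T$-Galois covers of a genus-$g$ curve that are branched at a single point, with ramification index $2$. It is finite \'etale over $\cM_{g,1}$, away from $P$. We map $X$ to $\cM_{g,1}$, for large $g$, and pull back a component of $\cH_g/\Out(T)$. The resulting cover is full by a topological argument (Theorem \ref{thm:monodromy}). However, the Galois group of $\QQ$ may permute the geometric components, and we need a component that it fixes. For this we show:

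\begin{theorem}\label{thm:point}
For every $g>|T|$, the admissible covers completion $\Hbar_g$ of $\cH_g$ has a smooth $\QQ$-rational point $f_\star$.
\end{theorem}

Being smooth, $f_\star$ belongs to only one geometric component. Being rational, it also belongs to each Galois conjugate of that component. So the component is defined over $\QQ$.

\subsection{Finding the rational point at infinity}
We take this strategy from Ramadas \cite{Ramadas}. She uses a smooth $\QQ$-rational admissible cover to show that the curve $\mathrm{Per}_n(0)$ of quadratic rational maps is irreducible over $\CC$ whenever it is irreducible over $\QQ$. In her setting, rational points are not expected to exist in the interior. In ours, a rational point in the interior would be a $T$-cover of a smooth curve over $\QQ$, branched at just one point, and these are hard to write down. At the boundary we can assemble a cover from copies of the single map $z\mapsto z^2+z^{-2}$. The gluing data are elements of $T$, and the Galois group does not move them (Section \ref{sec:point}).

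For Theorem \ref{thm:belyi}, the map to $\cM_{g,1}$ is explicit. Take $N=2^k$ and send $t\in\PP^1\setminus\{0,1,\infty\}$ to the plane curve
\begin{equation}\label{eq:fermat}
t\,u^N+(1-t)\,v^N=w^N,\qquad\text{marked at }(1:1:1).
\end{equation}
The points of our Belyi map above $t$ are certain $T$-covers of this curve, branched only at the marked point.

\begin{rem}
Roberts and Venkatesh \cite{RV}, following a question of Malle and Roberts \cite{MR}, conjecture that $\QQ$ itself has infinitely many extensions with Galois group $A_m$ or $S_m$ that are unramified outside $P$. We do not prove this. In Corollary \ref{cor:fields}, the layer $k$ depends on $m$.
\end{rem}

\subsection{Notes and references}
The closest earlier result is the full-monodromy theorem of Roberts and Venkatesh \cite{RV}. It gives full covers with bad reduction inside $P$, but their bases are configuration spaces of growing dimension. Roberts \cite{Roberts} restricted such covers to thrice-punctured lines, and supported his conjecture with computed examples. Other infinite families of full Belyi maps have unbounded sets of bad primes. For instance, the maps $cx^i(1-x)^j$ are bad at the primes dividing $ij(i+j)$, and the full covers that come from Markoff triples modulo $p$ \cite{MP,Chen} are built from $\mathrm{SL}_2(\mathbb F_p)$ with $p$ varying.

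Several of our tools are borrowed. Covers branched at one moving point are the Kodaira--Parshin construction \cite{Parshin,LV}. Section \ref{sec:stable} adapts arguments of Livingston \cite{Livingston} and Dunfield--Thurston \cite{DT} to a surface with boundary; see \cite{CLP} for general branched covers. The passage from $T^6$ to alternating monodromy is that of \cite{DT,RV}, and it uses the classification of finite simple groups. Normality of the point-pushing subgroup is used in a similar way in \cite{FL,CLT}. In genus zero, Fried \cite{Fried} used degenerate covers to find Hurwitz components defined over $\QQ$; see also \cite{DE}.

\section{Background: the moduli spaces}\label{sec:moduli}

\subsection{Pointed curves}
Let $\cM_{g,1}$ be the stack of smooth one-pointed curves of genus $g\ge2$. The orbifold fundamental group of $\cM_{g,1}(\CC)$ at $(Y,y)$ is the mapping class group $\Mod(Y,y)$. The map $Y\to\cM_{g,1}$ given by $y'\mapsto(Y,y')$ identifies $\pi_1(Y,y)$ with the \emph{point-pushing subgroup}. This is the normal subgroup of mapping classes that become trivial when $y$ is forgotten \cite[\S4.2]{FM}.

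We use the following form of Abhyankar's lemma \cite[XIII, 2.3 and 5.5]{SGA1}.
\begin{itemize}
\item[(A)] Let $B$ be a connected regular scheme whose generic point has characteristic zero. Let $\overline X\to B$ be a smooth proper curve, $D\subset\overline X$ a divisor that is finite \'etale over $B$, and $Z\to\overline X\setminus D$ a finite \'etale cover. Then the normalization $\overline Z$ of $\overline X$ in $Z$ is smooth and proper over $B$, and $Z$ is dense in each of its fibers.
\end{itemize}

\begin{lemma}\label{lem:family}
Let $X/R$ be as in Theorem \ref{thm:curves}. For arbitrarily large $g$ there is a morphism $\mu:X\to\cM_{g,1}$ with the following property. The geometric generic fiber of $X$ has a connected finite \'etale cover $Y^\circ$, with smooth completion $Y$, on which $\mu$ becomes the map $y\mapsto(Y,y)$.
\end{lemma}

\begin{proof}
First let $X=\PP^1\setminus\{0,1,\infty\}$. Since $2$ is invertible, \eqref{eq:fermat} is a smooth family of pointed curves of genus $(N-1)(N-2)/2$. Let $Y^\circ=\{\xi^N+\eta^N=1,\ \xi\eta\ne0\}$, mapping to $X$ by $t=\xi^N$. Over $Y^\circ$, the substitution $(u:v:w)\mapsto(\xi u:\eta v:w)$ turns \eqref{eq:fermat} into the constant Fermat curve $Y$, marked at $(\xi:\eta:1)$. This case suffices for Theorem \ref{thm:belyi}.

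In general, let $\Pi$ be the pro-$2$ fundamental group of the geometric generic fiber of $X$. Let $\Pi'$ be a term of its Frattini series, an open characteristic subgroup, and let $Y^\circ$ be the corresponding cover. Going down the series, the degree of $Y^\circ$ tends to infinity. So do its ramification indices over $D$, because $X$ is hyperbolic. By Riemann--Hurwitz, the genus of $Y$ tends to infinity.

Consider the first projection $X\times_RX\to X$, with its diagonal section. By \cite[XIII, 4.3 and 4.4]{SGA1}, it gives a split exact sequence
\[
1\to\Pi\to E\to\pi_1(X)\to1,
\]
where $E$ is a quotient of $\pi_1(X\times_RX)$ and the splitting $s$ comes from the diagonal. Since $\Pi'$ is characteristic, $\Pi'\cdot s(\pi_1(X))$ is an open subgroup of $E$. It defines a finite \'etale cover $\cY^\circ\to X\times_RX$ with a section over the diagonal. The restriction of this cover to a geometric fiber of the projection is the cover defined by $\Pi'$. By (A), $\cY^\circ$ completes to a smooth proper pointed curve over $X$. Let $\mu$ be its classifying map.

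Pull $\cY^\circ$ back to $Y^\circ$ in the first factor. The result is a cover of $Y^\circ\times X$ that restricts to the $\Pi'$-cover on each fiber, and that has a section over the graph of $Y^\circ\to X$. These two properties determine its subgroup of $\pi_1(Y^\circ\times X)$. The cover $Y^\circ\times Y^\circ$, with the diagonal section, has both properties. So the two pointed families are isomorphic.
\end{proof}

\subsection{The Hurwitz space and admissible covers}
An \emph{admissible $T$-cover} of a stable pointed curve $(B,y)$ is a nodal curve $C$ with a $T$-action and an identification $C/T=B$, such that:
\begin{itemize}
\item $C\to B$ is a $T$-torsor away from $y$ and the nodes;
\item the nodes of $C$ are exactly the points above the nodes of $B$;
\item the stabilizer of each node preserves its two branches, and acts on their tangent lines by inverse characters.
\end{itemize}
Let $\Hbar_g$ be the stack of connected admissible $T$-covers of stable one-pointed genus-$g$ curves, with ramification index $2$ above $y$. Let $\cH_g$ be the open substack where $B$ is smooth. We use the following facts \cite[\S\S3--4]{ACV}, \cite{BR}.
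\begin{itemize}
\item[(B)] $\Hbar_g$ is a smooth proper Deligne--Mumford stack over $\ZZ[1/P]$, and $\cH_g$ is dense in each fiber. The map $\cH_g\to\cM_{g,1}$ is proper and \'etale over $\ZZ[1/P]$.
\end{itemize}
Since $T$ has trivial center, the map $\cH_g\to\cM_{g,1}$ is representable, and hence finite \'etale. The group $\Out(T)$ acts freely on its fibers, so
\[
\cK_g:=\cH_g/\Out(T)\longrightarrow\cM_{g,1}
\]
is also finite \'etale over $\ZZ[1/P]$. Its fiber above a complex point $(Y,y)$ is the set $\Omega_g$ of kernels of surjections $\pi_1(Y\setminus y)\to T$ that send a loop around $y$ to an involution. The components of $\cK_{g,\CC}$ correspond to the orbits of $\Mod(Y,y)$ on $\Omega_g$.

\section{The monodromy group}\label{sec:monodromy}

\subsection{Surjections in large genus}\label{sec:stable}
Let $\Sigma_g$ be a compact oriented surface of genus $g$ with one boundary circle, based at a boundary point. Its fundamental group $\pi_g$ is free on $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$, and the boundary is $\partial=\prod_i[\alpha_i,\beta_i]$. The group $\Mod(\Sigma_g)$ of mapping classes fixing the boundary is the group of automorphisms of $\pi_g$ that fix $\partial$. It surjects onto $\Mod(Y,y)$, compatibly with an identification $\pi_g=\pi_1(Y\setminus y)$.

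Let $G$ be a finite group. Two homomorphisms $\pi_g\to G$ are \emph{equivalent} if they lie in one $\Mod(\Sigma_g)$-orbit. The \emph{stabilization} of $\rho:\pi_g\to G$ is its extension to $\pi_{g+1}$ that kills $\alpha_{g+1}$ and $\beta_{g+1}$.

\begin{lemma}\label{lem:handles}
\begin{enumerate}
\item If $\rho:\pi_{g+1}\to G$ kills $\alpha_{g+1}$ and $\rho|_{\pi_g}$ is surjective, then $\rho$ is equivalent to the stabilization of $\rho|_{\pi_g}$.
\item If $g\ge|G|(|G|+1)$, then every surjection $\pi_g\to G$ is equivalent to the stabilization of a surjection $\pi_{g-1}\to G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach a $1$-handle with belt circle $\alpha_{g+1}$ to the top of $\Sigma_g\times[0,1]$. The resulting $3$-manifold has top surface $\Sigma_{g+1}$, and $\rho$ factors through its fundamental group $\pi_g*\langle\beta_{g+1}\rangle$. Sliding a foot of the handle around a loop $\gamma\in\pi_g$ is a homeomorphism. On this free product, it fixes $\pi_g$ and multiplies $\beta_{g+1}$ by $\gamma^{\pm1}$. Since $\rho(\pi_g)=G$, a suitable $\gamma$ makes the image of $\beta_{g+1}$ trivial.

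(2) Consider the first $|G|$ handles. Two of the elements $\rho(\alpha_1\cdots\alpha_i)$, $0\le i\le|G|$, are equal, so $\rho$ kills some $\alpha_{i+1}\cdots\alpha_j$ with $i<j$. This element is represented by a nonseparating simple closed curve. After applying a mapping class supported on these $|G|$ handles, we may therefore assume that $\rho(\alpha_{|G|})=1$.

Do this in $|G|+1$ disjoint blocks of $|G|$ consecutive handles. By the pigeonhole principle, there are then $i<j$ with $\rho(\alpha_i)=\rho(\alpha_j)=1$ and $\rho(\beta_i)=\rho(\beta_j)$. Put $c=[\alpha_j,\beta_j]$. The automorphism
\[
(\alpha_j,\beta_j,\alpha_{j+1},\beta_{j+1})\mapsto(c\alpha_{j+1}c^{-1},\,c\beta_{j+1}c^{-1},\,\alpha_j,\,\beta_j)
\]
fixes $\partial$. As $\rho(c)=1$, it simply exchanges the values of $\rho$ on two adjacent handles. In this way we move the $j$th handle to the last position. The other handles still generate $G$, because $\rho(\beta_i)=\rho(\beta_j)$. Now apply (1).
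\end{proof}

Suppose that $G$ is perfect, and let $\widetilde G\to G$ be its universal central extension, with kernel $H_2(G,\ZZ)$. Lift $\rho:\pi_g\to G$ to $\widetilde\rho:\pi_g\to\widetilde G$, and set
\[
\lambda(\rho):=\widetilde\rho(\partial)\in\widetilde G.
\]
Since $\partial$ is a product of commutators, $\lambda(\rho)$ does not depend on the lift. It is unchanged by equivalence and by stabilization.

\begin{prop}\label{prop:stable}
Let $G$ be finite and perfect. For all large $g$, two surjections $\rho,\rho':\pi_g\to G$ with $\lambda(\rho)=\lambda(\rho')$ are equivalent.
\end{prop}

\begin{proof}
Let $E_g$ be the finite set of equivalence classes of surjections $\pi_g\to G$. By Lemma \ref{lem:handles}(2), stabilization $E_g\to E_{g+1}$ is surjective for large $g$. The sizes $|E_g|$ are then nonincreasing, so stabilization is bijective for all large $g$. It therefore suffices to show that $\rho$ and $\rho'$ become equivalent after several stabilizations.

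We have $\rho(\partial)=\rho'(\partial)$, so we can represent $\rho$ and $\rho'$ by maps $\Sigma_g\to BG$ that agree on the boundary. Glue them to obtain a map from the double of $\Sigma_g$ to $BG$. By Hopf's formula, its class in $H_2(G,\ZZ)$ is $\lambda(\rho)\lambda(\rho')^{-1}=1$. Oriented bordism agrees with homology in degree $2$, so the map extends over a compact connected oriented $3$-manifold $M$.

Regard $M$ as a cobordism from $\Sigma_g$ to $\Sigma_g$ that is a product along the boundary circle. Choose a handle decomposition consisting of $1$-handles followed by $2$-handles. The surface between the two kinds of handles has some genus $g+r$, and it is obtained from either end of $M$ by attaching $r$ one-handles. Seen from the first end, the homomorphism on this surface extends $\rho$ and kills the $r$ belt circles. By Lemma \ref{lem:handles}(1), applied $r$ times, it is equivalent to the $r$-fold stabilization of $\rho$. Seen from the other end, it is equivalent to the $r$-fold stabilization of $\rho'$.
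\end{proof}

\subsection{Pushing the branch point}

\begin{theorem}\label{thm:monodromy}
There is a constant $c>0$, depending only on $T$, such that the following holds for all large $g$. Every orbit $\Omega\subset\Omega_g$ of $\Mod(Y,y)$ has size $m\ge c|T|^g$, and the point-pushing subgroup acts on $\Omega$ as $A_m$ or $S_m$.
\end{theorem}

\begin{proof}
Take $g$ so large that Proposition \ref{prop:stable} holds for both $T$ and $T^6$. There is an equivalence class $O$ of surjections $\pi_g\to T$ such that $\Omega=\{\ker\rho:\rho\in O\}$. Let $\lambda_0$ be the value of $\lambda$ on $O$. By Proposition \ref{prop:stable}, $O$ consists of all surjections with $\lambda=\lambda_0$.

\emph{Size.} Put $g_1=|T|(|T|+1)$, and assume $g>g_1$. By Lemma \ref{lem:handles}(2), some $\rho_0\in O$ kills $\alpha_i$ and $\beta_i$ for all $i>g_1$. Changing the values $\rho_0(\alpha_i)$ for $i>g_1$ affects neither $\lambda$ nor surjectivity. So $|O|\ge|T|^{g-g_1}$, and $m\ge|T|^{g-g_1}/|\Aut(T)|$. In particular we may assume $m\ge6$.

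\emph{The mapping class group.} Take six distinct elements of $\Omega$, and write them as the kernels of $\rho_1,\dots,\rho_6\in O$. By Hall's lemma \cite{Hall}, surjections onto a nonabelian simple group with distinct kernels are jointly surjective. So $(\rho_1,\dots,\rho_6):\pi_g\to T^6$ is surjective. The universal central extension of $T^6$ is $\widetilde T^6$, and the invariant of this surjection is $(\lambda_0,\dots,\lambda_0)$, whichever six elements we took. By Proposition \ref{prop:stable} for $T^6$, the group $\Mod(Y,y)$ is $6$-transitive on $\Omega$. By the classification of finite simple groups, a $6$-transitive group of degree $m$ is $A_m$ or $S_m$ \cite{Cameron}.

\emph{The point-pushing subgroup.} Its image is normal in $A_m$ or $S_m$, so we need only show that the image is nontrivial. The surjection $\rho_0$ kills a nonseparating simple closed curve $\delta\subset Y\setminus y$. Let $\delta'$ be a curve such that $\delta\cup\delta'$ bounds an annulus in $Y$ containing $y$. In $Y\setminus y$, the curves $\delta$ and $\delta'$ and the puncture bound a pair of pants. Hence $\rho_0(\delta')$ is conjugate to the involution $\rho_0(\partial)$, and $\delta'\notin\ker\rho_0$.

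There is an isotopy of $Y$, starting at the identity, that carries $\delta$ to $\delta'$. Since $Y\setminus\delta'$ is connected, a further isotopy supported away from $\delta'$ returns $y$ to its original position. We obtain an element $\phi$ of the point-pushing subgroup with $\phi(\delta)=\delta'$. Then $\phi(\ker\rho_0)$ contains $\delta'$, so $\phi(\ker\rho_0)\ne\ker\rho_0$.
\end{proof}

\section{The smooth $\QQ$-rational point}\label{sec:point}

Fix $g>|T|$. By the Feit--Thompson theorem, $T$ contains an involution $a$. Glauberman's $Z^*$-theorem \cite{Glauberman} implies that every involution in a nonabelian finite simple group commutes with one of its other conjugates. So there is $b\in T$ such that $a':=bab^{-1}$ is distinct from $a$ and commutes with $a$. Choose also elements $h_1,\dots,h_{g-1}$ that generate $T$.

Let the Klein four-group $V=\langle a,a'\rangle$ act on $\PP^1_\QQ$ by $a(z)=-z$ and $a'(z)=1/z$. The quotient map is $q(z)=z^2+z^{-2}$. Its ramification is as follows:
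\[
\begin{array}{c|ccc}
\text{branch point}&\infty&2&-2\\ \hline
\text{fiber}&\{0,\infty\}&\{1,-1\}&\{\pm\sqrt{-1}\}\\
\text{stabilizer}&\langle a\rangle&\langle a'\rangle&\langle aa'\rangle
\end{array}
\]
Let $C^\nu=(T\times\PP^1_\QQ)/V$ be the induced $T$-curve. Its points are classes $[\tau,z]$, with $[\tau v,z]=[\tau,v(z)]$ for $v\in V$, and $T$ acts by left multiplication on $\tau$. We define $f_\star:C_\star\to B_\star$ by gluing.
\begin{itemize}
\item The base $B_\star$ is $\PP^1_\QQ$, with $\infty$ glued to $2$, and with $q(2i)$ glued to $q(2i+1)$ for $1\le i\le g-1$. Its marked point is $y=-2$.
\item The curve $C_\star$ is $C^\nu$, with the identifications
\[
[\tau,0]\sim[\tau b^{-1},1],\qquad[\tau,2i]\sim[\tau h_i,2i+1]\qquad(\tau\in T,\ 1\le i\le g-1).
\]
\item The map $f_\star$ sends $[\tau,z]$ to $q(z)$.
\end{itemize}

\begin{lemma}\label{lem:rational}
The cover $f_\star$ is a $\QQ$-rational point of $\Hbar_g$.
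\end{lemma}

\begin{proof}
The points $\infty$, $2$, $-2$, $q(2),q(3),\dots,q(2g-1)$ are distinct. So $(B_\star,y)$ is an irreducible stable pointed curve with $g$ nodes, of arithmetic genus $g$.

The stabilizer of $[1,0]$ in $T$ is $\langle a\rangle$. That of $[b^{-1},1]$ is $b^{-1}\langle a'\rangle b=\langle a\rangle$. Hence the first identification is a well-defined $T$-equivariant bijection between the fibers above $\infty$ and $2$. At each resulting node the stabilizer has order $2$, and it acts by $-1$ on both tangent lines. The group $T$ acts simply transitively on the fibers above $q(2i)$ and $q(2i+1)$. So the other identifications are also equivariant bijections, and they produce nodes with trivial stabilizer. The only remaining ramification is above $y$, with index $2$. Thus $f_\star$ is admissible.

The components of $C^\nu$ are indexed by $T/V$. For every $\tau$ and $i$, the component $\tau V$ is glued to $\tau h_iV$. Since the $h_i$ generate $T$, the curve $C_\star$ is geometrically connected. Finally, the action of $V$ is defined over $\QQ$ and all the glued points are rational. So $C_\star$, its $T$-action and $f_\star$ are defined over $\QQ$.
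\end{proof}

The stack $\Hbar_g$ is smooth by (B), so Lemma \ref{lem:rational} proves Theorem \ref{thm:point}.

\begin{lemma}\label{lem:component}
There is an open and closed substack $\cK_\star\subset\cK_g$ over $\ZZ[1/P]$ whose complex fiber is nonempty and connected.
\end{lemma}

\begin{proof}
Let $\Hbar_\star$ be the connected component of $\Hbar_g$ that contains $f_\star$. It is smooth over $\ZZ[1/P]$, so its generic fiber is irreducible over $\QQ$. Therefore $\Gal(\overline\QQ/\QQ)$ permutes its geometric components transitively. Each of these contains $f_\star$, because $f_\star$ is rational. By smoothness they are disjoint, so there is only one. By (B), $\Hbar_\star\cap\cH_g$ is then nonempty and irreducible over $\CC$. Let $\cK_\star$ be its image under the finite \'etale map $\cH_g\to\cK_g$.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorems \ref{thm:belyi} and \ref{thm:curves}]
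Choose $\mu:X\to\cM_{g,1}$ as in Lemma \ref{lem:family}, with $g$ large, and put
\[
W:=X\times_{\cM_{g,1}}\cK_\star.
\]
This is a finite \'etale cover of $X$. By Lemma \ref{lem:component}, the fiber of $\cK_\star$ above a complex point is a single orbit $\Omega\subset\Omega_g$. So $W$ has degree $m=|\Omega|\ge c|T|^g$.

To compute the monodromy on the geometric generic fiber, descend the data to a finitely generated field and embed that field in $\CC$. The monodromy group of $W$ contains that of its pullback to $Y^\circ$. On $Y^\circ$, the map $\mu$ is $y\mapsto(Y,y)$, and $\pi_1(Y^\circ)\to\pi_1(Y)$ is surjective. So the monodromy group of the pullback is the image of the point-pushing subgroup. By Theorem \ref{thm:monodromy}, it contains $A_m$.

For the other fibers, let $Z\to X$ be the finite \'etale cover parametrizing ordered $(m-2)$-tuples of distinct points in a fiber of $W$. A subgroup of $S_m$ is transitive on such tuples exactly when it contains $A_m$. So the geometric generic fiber of $Z$ is connected. By (A), $\overline Z$ is smooth and proper over $R$, and hence all of its geometric fibers are connected. The same follows for the dense open subset $Z$. Thus $W$ is full on every geometric fiber, which proves Theorem \ref{thm:curves}. Theorem \ref{thm:belyi} is the case $R=\ZZ[1/P]$ and $X=\PP^1\setminus\{0,1,\infty\}$.
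\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fields}]
We use the following theorem of Dvornicich and Zannier \cite[Corollary 1]{DZ}. Let $F\in\QQ^{\mathrm{ab}}[u,x]$, and suppose that $F(u^j,x)$ is irreducible over $\QQ^{\mathrm{ab}}$ for every $j\ge1$. Then $F(\zeta,x)$ is irreducible over $\QQ^{\mathrm{ab}}$ for all but finitely many roots of unity $\zeta$.

Let $W$ be a cover of degree $m\ge5$ given by Theorem \ref{thm:belyi}, and let $Z$ be as above. Put $\varphi(u)=(2+u+u^{-1})/4$. For each $j$, the map $u\mapsto\varphi(u^j)$ is geometrically Galois with dihedral group. So the monodromy group of the pullback of $W$ along this map is a normal subgroup of $A_m$ or $S_m$ with solvable quotient, and it contains $A_m$. The pullback of $Z$ is therefore geometrically irreducible.

Describe $\varphi^*Z$ birationally by a polynomial $F\in\QQ[u,x]$ that is monic in $x$. We have just verified the hypothesis of the theorem for $F$. So for all but finitely many $\zeta$, the group $\Gal(\overline\QQ/\QQ^{\mathrm{ab}})$ is transitive on the fiber of $Z$ above $\varphi(\zeta)$. Its action on the fiber of $W$ then contains $A_m$.

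Take $\zeta$ of order $2^{k+2}$, with $k$ large, and let $t=\varphi(\zeta)\in\QQ_k$. The numbers
\[
t=\tfrac14(1+\zeta)(1+\zeta^{-1})\qquad\text{and}\qquad1-t=\tfrac14(1-\zeta)(1-\zeta^{-1})
\]
are units away from $2$. Hence the fiber $W_t$ is finite \'etale over the ring of $P$-integers of $\QQ_k$. Its splitting field $L$ is unramified outside $P$, and $\Gal(L/\QQ_k)$ is $A_m$ or $S_m$. Since $\QQ_k/\QQ$ is Galois and ramified only at $2$, the Galois closure of $L$ over $\QQ$ is unramified outside $P$, and its group has $A_m$ as a composition factor.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:charp}]
Let $\ell$ be the characteristic. Take $T=A_5$ if $\ell\ge7$, take $T=\mathrm{PSL}_2(\mathbb F_7)$ if $\ell=5$, and take the Suzuki group $T=\mathrm{Sz}(8)$, of order $2^6\cdot5\cdot7\cdot13$, if $\ell=3$. Then $\ell\notin P$. Lift the curve to the ring of Witt vectors \cite[III, 7.4]{SGA1}, apply Theorem \ref{thm:curves}, and restrict to the special fiber.
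\end{proof}

\end{document}
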